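\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\ls}{\lesssim}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Small solutions of the 2-D potential flow equation\\ need not stay small after shock formation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lifespan theory of quasilinear wave equations follows a solution with data $\ve(u_0,u_1)$ up to its first singularity. A natural expectation is that the solution then continues as a small, decaying entropy solution. We show that this can fail. For the 2-D potential flow equation with adiabatic exponent $1<\gamma<3$, there is a nonempty open set of radial $C_0^\infty$ data $(u_0,u_1)$ with the following property. For all small $\ve$, the entropy solution forms two outgoing shocks, which merge and emit a converging shock of strength $\ve^6$. At a time of order $\ve^{-2}$ this shock reaches a strength that is independent of $\ve$. The solution is constructed on the whole plane up to that time. Consequently these data have no global radial entropy solution of small total variation.
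\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results and remarks}

We study the Cauchy problem for the potential flow of a polytropic gas in $\R^2$,
\begin{equation}\label{PF}
\left\{
\begin{aligned}
&\p_t\rho+\operatorname{div}(\rho\nabla u)=0,\qquad
\rho=\Big(1-(\gamma-1)\big(\p_tu+\tfrac12|\nabla u|^2\big)\Big)^{\frac1{\gamma-1}},\\
&(u,\p_tu)(0,x)=(\ve u_0,\ve u_1)(x).
\end{aligned}
\right.
\end{equation}
Here $1<\gamma<3$, and $u_0,u_1\in C_0^\infty(\R^2)$ are radial and supported in $\{|x|\le M_0\}$. For smooth $u$, \eqref{PF} is the quasilinear wave equation
\[
\Box u=-2\nabla u\cdot\nabla\p_tu-(\gamma-1)\big(\p_tu+\tfrac12|\nabla u|^2\big)\Delta u-\sum_{i,j}\p_iu\,\p_ju\,\p^2_{ij}u.
\]
It violates the first null condition, and its classical lifespan has order $\ve^{-2}$. At that time $|\p u|=O(\ve^2)$. Our subject is what happens afterwards.

Let $r=|x|$ and $v=\p_ru$. A \emph{radial entropy solution} is a radial Lipschitz weak solution for which $(\rho,v)$ has locally bounded variation in $r>0$ and every jump satisfies the Lax conditions.

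Let $u_{lin}$ solve $\Box u_{lin}=0$ with data $(u_0,u_1)$. The \emph{profile} of the data is
\[
f(q)=\lim_{r\to\infty}r^{1/2}\p_ru_{lin}(r+q,r).
\]
It is smooth, vanishes for $q\le-M_0$, and tends to zero at infinity with all its derivatives \cite[Section 6.2]{Ho}. The far field is modelled by Burgers' equation $\p_\tau Y=Y\p_qY$ with $Y|_{\tau=0}=f$, whose characteristics are $q=\al-\tau f(\al)$. A shock at time $\tau$ joins two characteristics with labels $\al^a<\al^b$ (ahead and behind) that obey the equal area rule
\begin{equation}\label{area}
\int_{\al^a}^{\al^b}(1-\tau f')\,d\al=0,\qquad \int_{\al^a}^{\al^b}f\,(1-\tau f')\,d\al=0.
\end{equation}

\begin{definition}\label{def}
We call $f$ a \emph{two-shock profile} if there are $0<\tau_1<\tau_2<\tau_*$, $\al_1<\al_2$ and functions $\al_j^a,\al_j^b$ on $[\tau_j,\tau_*]$, $j=1,2$, with the following properties.
\begin{itemize}
\item[(H1)] $\tau_jf'(\al_j)=1$, $f''(\al_j)=0$ and $f'''(\al_j)<0$. The functions $\al_j^a,\al_j^b$ are smooth in $\sqrt{\tau-\tau_j}$. At $\tau_j$ both equal $\al_j$, and their derivatives in this variable differ. For $\tau>\tau_j$ they satisfy $\al^a_j<\al^b_j$ and \eqref{area}.
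\item[(H2)] For $\tau\le\tau_*$ one has $\tau f'(\al)<1$ outside the open intervals $(\al_j^a(\tau),\al_j^b(\tau))$, except at the two points $(\tau_j,\al_j)$.
\item[(H3)] $\al_1^b(\tau_*)=\al_2^a(\tau_*)$.
\item[(H4)] $2\tau_*f'<1$ outside $(\al_1^a(\tau_*),\al_2^b(\tau_*))$.
\end{itemize}
\end{definition}

In words, the Burgers solution forms two generic shocks, they merge at time $\tau_*$, and nothing else breaks before $2\tau_*$. We put $t_j=(\tau_j/(\gamma+1))^2$ for $j=1,2,*$.

\begin{theorem}\label{thm}
Let $1<\gamma<3$. The radial $C_0^\infty$ data with a two-shock profile form a nonempty set, which is open for the $H^{k+1}\times H^k$ norm when $k$ is large. There is a constant $c_0>0$, depending only on $\gamma$, such that the following holds for all data in this set and all sufficiently small $\ve>0$.

Problem \eqref{PF} has a radial entropy solution on $[0,T^*_\ve]\times\R^2$, where $\ve^2T^*_\ve\to2t_*$. Its gradient is $C^1$ away from the axis and the following shocks.
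\begin{itemize}
\item[(i)] Two outgoing shocks are born at times $(t_j+o(1))\ve^{-2}$, $j=1,2$. They merge at time $(t_*+o(1))\ve^{-2}$.
\item[(ii)] An outgoing shock and a converging shock $r=R(t)$ leave the merging point. Across the converging shock,
\[
C^{-1}\ve^5R(t)^{-1/2}\le[\rho]\le C\ve^5R(t)^{-1/2},
\]
where $C$ is independent of $\ve$.
\end{itemize}
At the final time, $C^{-1}\ve^{10}\le R(T_\ve^*)\le C\ve^{10}$ and
\begin{equation}\label{big}
\|\rho(T^*_\ve)-1\|_{L^\infty}\ge c_0,\qquad \|\nabla u(T^*_\ve)\|_{L^\infty}\ge c_0.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
There is $c_*>0$, depending only on $\gamma$, such that the following holds for the data and $\ve$ of Theorem \ref{thm}. Let $T\le T^*_\ve$. Consider a radial entropy solution on $[0,T]$, at rest for large $r$, for which $(\rho,v)(t,\cdot)$ has total variation at most $c_*$ on $(0,\infty)$ for each $t$. Then it coincides with the solution of Theorem \ref{thm}. In particular, no such solution exists on $[0,T^*_\ve]$.
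\end{corollary}

\begin{remark}
The data are fixed, smooth and compactly supported, and only $\ve$ tends to zero. Thus the state of rest is nonlinearly unstable in $L^\infty$ under perturbations that are small in every weighted Sobolev norm. Glimm's theorem \cite{Gl} has no analogue for \eqref{PF}, even for smooth radial data.
\end{remark}

\begin{remark}
The restriction $\gamma<3$ fixes the sign of the wave reflected when one weak shock overtakes another; see \eqref{K0}. This sign depends on the jump conditions. We use those of the wave equation itself, as in \cite{GR}. For the isentropic Euler jump conditions the reflected wave is a rarefaction. For the full Euler system it is a shock when $\gamma>5/3$, as von Neumann observed (see \cite{CF}). Neither system is treated here.
\end{remark}

\begin{remark}
The constant $c_0$ is small. We do not prove that the density becomes infinite, although we expect the shock to keep strengthening. The theorem also leaves open whether the far field eventually becomes an $N$-wave. It shows that a proof of such a statement for all small data cannot rest on uniform smallness of the solution.
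\end{remark}

\begin{remark}
There is no obstacle in Theorem \ref{thm}. A radial solution satisfies the slip condition on every ray from the origin, so the solution also solves the Neumann problem outside an infinite wedge with vertex at the origin. We make no claim for compact obstacles.
\end{remark}

\subsection{Previous results}

$\bullet$ \emph{Up to the first singularity.} For the Cauchy problem, the sharp lower bound of the lifespan is due to John and H\"ormander (see \cite{Ho}). Shock formation was proved by Alinhac \cite{Al} in two dimensions and by Christodoulou \cite{Ch1} for three-dimensional fluids; see also \cite{KWYY}. For 2-D exterior domains, Ding, Hou and Yin \cite{DHY} and Hou and Yin \cite{HY} recently obtained the remaining lower bounds, which have the same order as in the Cauchy problem. The question studied here was prompted by \cite{HY}.

$\bullet$ \emph{Shortly afterwards.} A single shock has been constructed near its birth point by Lebaud \cite{Le}, by Yin \cite{Yi} for small spherical data, and in \cite{CL,Ch2,BDSV}. These constructions cover a short time after the birth.

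$\bullet$ \emph{Long times.} Landau \cite{La} and Whitham \cite{Wh} predicted that a weak pulse becomes a decaying $N$-wave. Ginsberg and Rodnianski \cite{GR} proved global existence and decay for 3-D potential flow, for data that already contain two shocks and are close to an $N$-wave. The passage from smooth data to that regime is not addressed there.

$\bullet$ \emph{Focusing.} Converging waves of unbounded amplitude go back to Guderley \cite{Gu}; see \cite{JT,MRRS,CSV} for rigorous constructions. Those flows come from large data. Rauch \cite{Ra} used linear focusing to show that BV estimates fail in several dimensions. Linear focusing cannot enlarge data that are small in a high Sobolev norm. In Theorem \ref{thm}, the incoming discontinuity is created by the nonlinear evolution.

We know of no earlier result in which data $\ve(u_0,u_1)$ for \eqref{PF} lead to a solution of size independent of $\ve$. The two physical ingredients are classical: the reflection by overtaking shocks \cite{CF}, and the growth $R^{-1/2}$ of a weak cylindrical shock \cite{Wh}.

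\subsection{Sketches of the proof}

Put $\dl=\ve^2$ and rescale space and time by $\dl$. The solution is then a pulse of width and amplitude $\dl$, which breaks at time of order one.

The first difficulty is to construct the shocks uniformly in $\dl$, from their birth to their merger. We use characteristic coordinates, as in \cite{CL}. Once the unknowns are scaled, the equations remain regular at $\dl=0$. The jump conditions become four scalar equations, which at $\dl=0$ reduce to \eqref{area}. One application of the implicit function theorem gives a shock on the whole time interval.

The second difficulty is that each birth emits an incoming singularity of type $s_+^{3/2}$. It reaches the axis before the converging shock does. We show that it is small in $H^{19/10}$, so the rough well-posedness theorem of Smith and Tataru carries it through the axis.

The merger emits an incoming shock of strength $\dl^3$. Behind this shock, the geometric terms couple the two wave families with a coefficient of order one on each dyadic scale. An explicit computation shows that this coupling is a contraction. We can therefore follow the shock until its strength $\dl^3R^{-1/2}$ reaches a fixed constant.

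Section \ref{s2} contains the preliminaries. The outgoing shocks are constructed in Section \ref{s3} and the flow behind them in Section \ref{s4}. Section \ref{s5} treats the converging shock and completes the proofs.

\medskip
\noindent\textbf{Notations:}
\begin{itemize}
\item $\theta=(\gamma-1)/2\in(0,1)$, $\dl=\ve^2$ and $\tau(t)=(\gamma+1)\sqrt t$.
\item From now on $(t,r)$ are the rescaled variables, $\phi(t,x)=\dl\,u(t/\dl,x/\dl)$ and $q=(t-r)/\dl$. The function $\phi$ solves the same equation as $u$.
\item At a shock, the indices $a$ and $b$ mean ahead and behind, $[g]=g_b-g_a$ and $\bar g=(g_a+g_b)/2$.
\item $o(1)$ refers to $\dl\to0$ with $(u_0,u_1)$ fixed. Constants in $O(\cdot)$, $\ls$ and $\approx$ do not depend on $\dl$.
\end{itemize}

\section{Preliminaries}\label{s2}

\subsection{Riemann invariants and jump conditions}

Let $c=\rho^\theta$, $\sigma=(c-1)/\theta$ and $B=v^2/2+\sigma+\theta\sigma^2/2$. For radial solutions,
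\begin{equation}\label{cons}
\p_t(r\rho)+\p_r(r\rho v)=0,\qquad \p_tv+\p_rB=0,\qquad d\phi=-B\,dt+v\,dr.
\end{equation}
Put $w=(\sigma+v)/2$, $z=(\sigma-v)/2$, $U=(w,z)$, and
\[
\lambda_+=v+c=1+(1+\theta)w-(1-\theta)z,\qquad \lambda_-=v-c=-1+(1-\theta)w-(1+\theta)z.
\]
With $L_\pm=\p_t+\lambda_\pm\p_r$, the $C^1$ solutions of \eqref{cons} satisfy
\begin{equation}\label{RI}
L_+w=L_-z=S,\qquad S=-\frac{cv}{2r}.
\end{equation}
We write $p=\p_rw$ and $y=\p_rz$. Along the characteristics,
\begin{equation}\label{Ric}
L_+p=-(\p_r\lambda_+)p+\p_rS,\qquad L_-y=-(\p_r\lambda_-)y+\p_rS.
\end{equation}

\begin{lemma}\label{lem:RH}
For small states, the Rankine--Hugoniot conditions for \eqref{cons} are
\[
\begin{aligned}
&[z]=K[w]^3,&&\dot r=\bar v+\bar c/\mathsf H&&\text{for an outgoing shock},\\
&[w]=K[z]^3,&&\dot r=\bar v-\bar c/\mathsf H&&\text{for an incoming shock}.
\end{aligned}
\]
Here $\mathsf H=1+O([c]^2)$. The coefficient $K$ is a smooth function of the state ahead and of the strength ($[w]$ or $[z]$, respectively). Its value at zero is
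\begin{equation}\label{K0}
K_0=(1-\theta^2)/48>0.
\end{equation}
The Lax inequalities hold strictly if and only if the strength is positive.
\end{lemma}

\begin{proof}
The jump conditions are $(\dot r-\bar v)[\rho]=\bar\rho[v]$ and $(\dot r-\bar v)[v]=\bar c[\sigma]$. Put $x=[c]/(2\bar c)=\theta[\sigma]/(2\bar c)$. Since $\rho=c^{1/\theta}$, we have $[\rho]/\bar\rho=2\tanh(\theta^{-1}\operatorname{artanh}x)$. Hence $[v]=\pm\mathsf H[\sigma]$ and $\dot r=\bar v\pm\bar c/\mathsf H$, where
\[
\mathsf H^2=\frac\theta x\tanh\Big(\frac{\operatorname{artanh}x}\theta\Big)=1-\frac{\theta^{-2}-1}3x^2+O(x^4).
\]
For the upper sign, $[w]=\frac12(1+\mathsf H)[\sigma]$ and $[z]=\frac12(1-\mathsf H)[\sigma]$. This gives \eqref{K0}. The lower sign exchanges $w$ and $z$. Finally, $\dot r$ is the mean of the corresponding characteristic speeds up to $O([c]^2)$, which gives the last assertion.
\end{proof}

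\begin{lemma}\label{lem:tr}
Consider a piecewise $C^1$ solution with small values. On an incoming shock $r=R(t)$ of strength $j=[z]>0$,
\begin{align}
\frac d{dt}\log(j\sqrt R)&=O\Big(|y_a|+|y_b|+\frac{|v_a|+j}R\Big),\label{j}\\
p_b&=p_a+O\Big(j|p_a|+\frac jR+j^3(|y_a|+|y_b|)\Big).\label{pb}
\end{align}
On an outgoing shock of strength $J=[w]>0$,
\begin{equation}\label{J}
\frac{\dot J}J=O\Big(|p_a|+|p_b|+\frac1r\Big),\qquad y_b=y_a+O\Big(J|y_a|+\frac Jr+J^3(|p_a|+|p_b|)\Big).
\end{equation}
\end{lemma}

\begin{proof}
On the incoming shock, \eqref{RI} gives
\[
\frac{dj}{dt}=[S]+[(\dot R-\lambda_-)y],\qquad \frac d{dt}(Kj^3)=[S]+[(\dot R-\lambda_+)p].
\]
On both sides, $\dot R-\lambda_-=O(j)$ and $\dot R-\lambda_+$ is close to $-2$. Moreover
\[
[S]=\frac j{2R}\big(\bar c+O(|v_a|+j)\big),\qquad \dot R=-\bar c+O(|v_a|+j).
\]
The terms containing $\bar c$ cancel in the derivative of $\log(j\sqrt R)$. This proves \eqref{j}, and the second identity then gives \eqref{pb}. The proof of \eqref{J} is the same with the families exchanged.
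\end{proof}

\subsection{Results quoted from the literature}

\textbf{(A)} \cite{Kl}, \cite[Section 6.5]{Ho}. Let $\Gamma$ range over the translations, the rotation, the boosts and the scaling field. Given $N$, there is $t_0>0$ such that, for small $\ve$ and in the original variables, $u$ is smooth for $t\le2t_0\ve^{-2}$ and $\|\p\Gamma^Iu\|_{L^2}\ls\ve$ for $|I|\le N$.

\textbf{(B)} \cite{LY,Li}. In $r>0$, $C^1$ data for \eqref{cons} have a unique local $C^1$ solution. Suppose that piecewise $C^1$ data have one small jump, whose Riemann problem is solved by two nontrivial Lax shocks. Then there is a local piecewise $C^1$ solution with two shocks. These solutions continue as long as their $C^1$ norms on the pieces stay bounded and the shocks stay separated, weak, of strength bounded below, and away from $r=0$.

\textbf{(C)} \cite{ST}; see \cite[Section 1]{AIT} for metrics depending on $\p\phi$. Let $s>7/4$ and $T>0$. If the Cauchy data are small in $H^{s+1}\times H^s(\R^2)$, the wave equation \eqref{PF} has a unique solution on $[0,T]$ with $\p\phi\in C_tH^s$ and $\p^2\phi\in L^4_tL^\infty$. The $C_tH^s$ norm tends to zero with the data.

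\textbf{(D)} \cite{BD}. Consider a strictly hyperbolic system of conservation laws on the line. Weak solutions of sufficiently small total variation, continuous in time with values in $L^1$, whose jumps satisfy the Liu condition, are determined by their initial data. For weak genuinely nonlinear shocks, the Liu and Lax conditions agree.

\subsection{The classical stage}

Put $W=w/\dl$, $Z=z/\dl^2$, $\Phi=\phi/\dl^2$, and
\[
V=W-\dl Z,\qquad \Psi=2Z+\tfrac12V^2+\tfrac\theta2(W+\dl Z)^2.
\]
Then \eqref{cons} gives $d\Phi=-\Psi\,dt-V\,dq$.

\begin{lemma}\label{lem:cl}
Given $N$, there is $t_0\in(0,t_1/2)$ such that, for small $\dl$, $\phi$ is smooth for $t\le2t_0$ and the following hold.
\begin{itemize}
\item[(i)] As a function of $(t,q)$, $(W,Z,\Phi)$ converges in $C^N_{loc}((0,2t_0]\times\R)$. The limit satisfies $W=t^{-1/2}f(\al)$ on $q=\al-\tau(t)f(\al)$, $\Phi_q=-W$ and $Z=\Phi/(4t)$.
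\item[(ii)] On $t=t_0$, $r\ge t_0/2$, one has $|U|+|y|+|L_+y|\ls\dl$ and $|p|\ls(1+|q|)^{-3/2}$.
\item[(iii)] For each $d>0$, $\p\phi\to0$ in $C^2$ on $\{t=t_0,\ r\le t_0-d\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply (A) with more than $N$ derivatives. In the rescaled variables the translations become $\dl\p$, and the Klainerman--Sobolev inequality gives
\begin{equation}\label{KS}
|\Gamma^I\p\phi|\ls\dl\,t^{-1/2}(1+|q|)^{-1/2}.
\end{equation}
Recall that $|\p g|\ls\dl^{-1}(1+|q|)^{-1}|\Gamma g|$. This gives (iii) and the bound for $p$. For $r\ge t_0/2$, the field
\[
L_+=(\p_t+\p_r)+\dl^{-1}(\lambda_+-1)\,\dl\p_r
\]
is a combination of the $\Gamma$'s whose coefficients have bounded $\Gamma$-derivatives. Since $2cy=L_+z-S$, the rest of (ii) follows.

In the coordinates $(t,q)$, the coordinate derivatives are $\p_t+\p_r$ and $-\dl\p_r$. Integrating \eqref{KS} from $q=-M_0$ therefore bounds $\Phi$ locally, together with its derivatives. The pair $(W,Z)$ is a smooth function of $(\Phi_t,\Phi_q,\dl)$, so it is bounded as well. By \eqref{RI}, any subsequential limit satisfies
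\[
W_t-(1+\theta)WW_q=-W/(2t),\qquad Z_q=-W/(4t),\qquad \Phi_q=-W.
\]
Thus $\sqrt t\,W$ is a Lipschitz solution of Burgers' equation in the time $\tau(t)$. In the original variables, the energy inequality gives $\|\p\Gamma^I(u-\ve u_{lin})\|_{L^2}\ls\ve^2\sqrt{1+t}$. Hence the limit satisfies $|\sqrt t\,W-f|\ls\sqrt t$. This identifies the limit and proves (i).
\end{proof}

We fix $N$ large enough for the two uses of Lemma \ref{lem:dev} below, and then fix $t_0$. Put $p_*=(20(1+\theta)t_*)^{-1}$. Fix $A>M_0$ so large that $(-A+1,A-1)$ contains all the labels in Definition \ref{def}, and that
\begin{equation}\label{A}
|p|\le p_*\qquad\text{on }t=t_0,\quad r\ge t_0/2,\quad q\ge A-\tau(t_0)|f(A)|-1.
\end{equation}

\section{Construction of the two outgoing shocks}\label{s3}

\subsection{The characteristic system}

Let $\al$ label outgoing characteristics and $\beta$ label incoming ones. Put
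\[
\mu=-(1+\theta)W+(1-\theta)\dl Z,\qquad \nu=(1-\lambda_-)^{-1},\qquad \hat S=-cV/(2r),\qquad r=t-\dl q.
\]
For $X=(t,q,W,Z,\Phi)$ as a function of $(\al,\beta)$, equations \eqref{cons} and \eqref{RI} become
\begin{gather}
q_\beta=\mu t_\beta,\qquad W_\beta=\hat St_\beta,\qquad \Phi_\beta=-\Psi t_\beta-Vq_\beta,\label{beta}\\
t_\al=\dl\nu q_\al,\qquad Z_\al=\nu\hat Sq_\al,\label{alpha}\\
\Phi_\al=\chi q_\al,\qquad\text{where }\chi=-V-\dl\nu\Psi.\label{phial}
\end{gather}
All coefficients are smooth in $X$ and $\dl$, including at $\dl=0$. We call a solution of \eqref{beta}--\eqref{phial} a \emph{sheet}.

Differentiate \eqref{beta} in $\al$ and \eqref{alpha} in $\beta$. Since $1-\dl\nu\mu\ne0$, the result can be solved for the mixed derivatives:
\begin{equation}\label{wm}
X_{\al\beta}=\cB_\dl(X)(X_\al,X_\beta),
\end{equation}
where $\cB_\dl(X)$ is bilinear and smooth in $(X,\dl)$. This equation is unchanged if $\beta$ is reparametrized.

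Conversely, a solution of \eqref{wm} is a sheet if \eqref{beta} holds on one line $\al=\text{const}$ and \eqref{alpha}, \eqref{phial} hold on one line $\beta=\text{const}$. For \eqref{beta} and \eqref{alpha} this holds by construction. For \eqref{phial}, note that
\[
d(-B\,dt+v\,dr)=dw\wedge(dr-\lambda_+dt)-dz\wedge(dr-\lambda_-dt).
\]
This vanishes by \eqref{beta} and \eqref{alpha}. So $\Psi\,dt+V\,dq$ is closed, and the same algebraic identity holds at $\dl=0$.

At $\dl=0$ there is an explicit smooth sheet $X^\circ$, which we call the \emph{model}:
\begin{equation}\label{model}
t=\beta,\quad q=\al-\tau(\beta)f(\al),\quad W=\frac{f(\al)}{\sqrt\beta},\quad \Phi=-\int_{-A}^\al Wq_\al\,d\al,\quad Z=\frac\Phi{4\beta}.
\end{equation}

For $\dl>0$ we pose a Goursat problem. On $\al=-A$ we prescribe the state of rest, with $t=\beta$ and $q=-A$. On $\beta=t_0$ we prescribe the classical solution along the incoming characteristic through $(t,q)=(t_0,-A)$, labelled by $q=\al-\tau(t_0)f(\al)$. By Lemma \ref{lem:cl}, these data converge to those of the model.

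The linearization of \eqref{wm} is a linear Goursat problem, which is solvable on any rectangle. Hence, for small $\dl$, there is a sheet $X^{0}$ on $[-A,A]\times[t_0,4t_*]$, and $X^0\to X^\circ$ in $C^N$. Here and below, a rectangle may be enlarged or shrunk slightly.

\subsection{Development of one shock}

Differentiating \eqref{area} gives
\begin{equation}\label{expand}
(1-\tau f'(\al^b))\frac{d\al^b}{d\tau}=-(1-\tau f'(\al^a))\frac{d\al^a}{d\tau}=\frac12\big(f(\al^b)-f(\al^a)\big)>0.
\end{equation}
So the intervals $(\al^a_j,\al^b_j)$ expand strictly, and the functions $\al_j^a,\al_j^b$ extend slightly past $\tau_*$.

For $s\in(0,s_1]$, let $\cC^k$ be the Banach algebra of functions $g(s)$ with $(s\p_s)^lg$ bounded and continuous for $l\le k$. Let $\mathcal D^k$ be the space of functions $D(\al,s)$ with
\[
s^{-3}\p_\al^i(s\p_s)^lD\ \text{ bounded and continuous for }i\le k+3,\ l\le k.
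\]

\begin{lemma}\label{lem:dev}
Let $j\in\{1,2\}$ and $k\ge3$, and let $N$ be large in terms of $k$. Let $X^a$ be a family of sheets on a neighbourhood of $[-A,A]\times[t_j,t_*]$, with $X^a\to X^\circ$ in $C^N$ as $\dl\to0$. Then, for small $\dl$, there is a point $(\hat\al,\hat\beta)\to(\al_j,t_j)$ where $q^a_\al=q^a_{\al\al}=0$.

Put $s=(\beta-\hat\beta)^{1/2}$. From $\beta=\hat\beta$ up to a fixed value beyond $t_*$, there are a sheet $X^b$ and labels $\al^a=\hat\al+s\xi^a(s)$, $\al^b=\hat\al+s\xi^b(s)$ with the following properties.
\begin{itemize}
\item[(i)] $X^b-X^a\to0$ in $\mathcal D^k$, and $\xi^a,\xi^b$ converge in $\cC^k$ to their values for the model.
\item[(ii)] Writing $[G]=G^b(\al^b,\beta)-G^a(\al^a,\beta)$, one has
\begin{equation}\label{jumps}
[t]=[q]=[\Phi]=0,\qquad [Z]=\dl K[W]^3,\qquad [W]>0\ \text{ for }s>0.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1. The birth point.} By (H1), the Jacobian of $(q_\al,q_{\al\al})$ for the model is nonzero at $(\al_j,t_j)$. This gives $(\hat\al,\hat\beta)$. Translate the labels so that $\hat\al=0$. Taylor's formula shows that $s^{-2}q^a_\al(s\xi,\hat\beta+s^2)$ is a $C^{N-3}$ function of $(\xi,s)$, which depends continuously on $X^a$. At $s=0$ it equals $b_2\xi^2-b_1$, with $b_1,b_2>0$.

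We use $(\dl,X^a)$ as a parameter. It ranges over the $C^N$ sheets near the model that satisfy $q_\al=q_{\al\al}=0$ at the birth point.

\emph{Step 2. The sheet behind.} Write $X^b=X^a+D$. We require $D=0$ on $s=0$, and
\[
D_t(0,s)=s^4g(s),\qquad D_Z(0,s)=s^3\zeta(s),
\]
where $g,\zeta\in\cC^k$ are small unknowns. Here $D_t,D_Z$, and so on denote the components of $D$. The other components on $\al=0$ are found by integrating \eqref{beta} in $s$. For instance,
\[
\p_sD_q=\big(\mu(X^b)-\mu(X^a)\big)\p_st^a+\mu(X^b)\,\p_s(s^4g),\qquad \p_st^a=O(s).
\]
The operator $\int_0^s(\cdot)\,ds'/s'$ maps $s^n\cC^{k-1}$ into $s^n\cC^k$ for $n>0$. Hence
\begin{equation}\label{s4}
D_t,\ D_q,\ D_W,\ D_\Phi\in s^4\cC^k\qquad\text{on }\al=0.
\end{equation}
Equation \eqref{wm} takes the form
\[
D=D(0,s)+\int_0^\al\!\!\int_0^s\Big\{\cB_\dl(X^a+D)\big(\p_\al(X^a+D),\p_s(X^a+D)\big)-\cB_\dl(X^a)(\p_\al X^a,\p_sX^a)\Big\}.
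\]
Each integration recovers the derivative lost in the same variable. So the right side is a smooth map of $D$ in $\mathcal D^k$.

The linearized equation at $D=0$ is a linear Goursat problem. It is uniquely solvable in $\mathcal D^k$. To see this, apply Gronwall's inequality to $s^{-3}\p_\al D$ and $s^{-2}\p_sD$ with the weight $e^{-n(|\al|+s)}$, $n$ large, and then to their derivatives. We obtain $D\in\mathcal D^k$ as a $C^1$ function of $(g,\zeta)$, vanishing at $(0,0)$. This function and its derivative are continuous in the parameter. By the preceding subsection, $X^b$ is a sheet.

\emph{Step 3. The jump equations.} Let $\nu_0,\chi_0$ be the values of $\nu,\chi$ on $X^a$ at $(0,s)$. Define
\[
\begin{aligned}
E_1&=s^{-4}\big([t]-\dl\nu_0[q]\big),&E_2&=s^{-3}[q],\\
E_3&=s^{-4}\big([\Phi]-\chi_0[q]\big),&E_4&=s^{-3}\big([Z]-\dl K[W]^3\big).
\end{aligned}
\]
The equalities in \eqref{jumps} say that $E=(E_1,\dots,E_4)$ vanishes. Each jump can be written as
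\[
[G]=\int_{s\xi^a}^{s\xi^b}\p_\al G^a\,d\al+D_G(s\xi^b,s).
\]
By \eqref{alpha}, \eqref{phial} and Step 1, the integrals that occur in $E_2,E_4$ carry a factor $s^3$. Those in $E_1,E_3$ carry a factor $s^4$, because $\nu-\nu_0$ and $\chi-\chi_0$ vanish at $\al=0$. Also $[W]\in s\,\cC^k$. Finally,
\[
D_G(s\xi,s)=D_G(0,s)+s\xi\int_0^1(\p_\al D_G)(\vartheta s\xi,s)\,d\vartheta.
\]
By \eqref{s4}, this lies in $s^4\cC^k$ for $G=t,q,\Phi$.

Thus $(\xi^a,\xi^b,g,\zeta)\mapsto E$ is a $C^1$ map in $(\cC^k)^4$. It is continuous in the parameter, together with its derivative. For the model, it vanishes when $g=\zeta=0$ and the labels are those of (H1). Indeed, $E_2=E_3=0$ is \eqref{area}, and $[Z]=[\Phi]/(4\beta)$.

\emph{Step 4. The linearization at the model.} When $\dl=0$, $t^b$ does not depend on $\al$. Hence $E_1=g$.

If also $g=0$, then \eqref{beta} and \eqref{alpha} give
\[
D_W=D_q=0,\qquad D_Z=s^3\zeta,\qquad D_\Phi=-4\int_0^s s'^4\zeta\,ds'.
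\]
Since $Z^\circ=\Phi^\circ/(4\beta)$, it follows that
\[
E_4-\frac{sE_3+\chi_0E_2}{4\beta}=\zeta+\frac1{\beta s^3}\int_0^ss'^4\zeta\,ds'.
\]
The right side is an invertible Volterra operator on $\cC^k$.

It remains to consider the matrix $\p(E_2,E_3)/\p(\xi^a,\xi^b)$. Its entries are smooth in $s$. As $\chi=-W$ at $\dl=0$, its determinant is
\begin{equation}\label{det}
\pm\,s^{-5}\,q_\al(\al^a)\,q_\al(\al^b)\,[W].
\end{equation}
For $s>0$ this is nonzero by (H2) and \eqref{area}. At $s=0$, the equations $E_2=E_3=0$ say that $b_2\xi^2-b_1$ and $\xi(b_2\xi^2-b_1)$ have integral zero over $(\xi^a,\xi^b)$. Since $\xi^a<\xi^b$, this forces
\begin{equation}\label{xi}
\xi^b(0)=-\xi^a(0)=(3b_1/b_2)^{1/2}.
\end{equation}
So $s^{-2}q_\al\to2b_1$ at both labels, and $s^{-1}[W]$ has a positive limit. Hence \eqref{det} is bounded away from zero.

The linearization is therefore triangular and invertible. The implicit function theorem gives (i) and the equalities in (ii). The positive lower bound for $s^{-1}[W]$ persists for small $\dl$.
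\end{proof}

\subsection{The solution up to the merger}

Apply Lemma \ref{lem:dev} with $j=1$, $X^a=X^0$ and $k$ large, and call the new sheet $X^1$. Since $t_2>t_1$, $X^1$ converges to the model in $C^k$ near $\{t_2\le\beta\le t_*\}$. So we may apply the lemma again with $j=2$, $X^a=X^1$ and $k=3$, to obtain $X^2$.

Denote the birth points by $(\hat\al_j,\hat\beta_j)$ and the new labels by $\al_j^a(\beta),\al_j^b(\beta)$. For $\beta\le\hat\beta_j$, set $X^j=X^{j-1}$ and $\al^a_j=\al^b_j=\hat\al_j$. By (H3) and \eqref{expand}, there is a first $\beta_*=t_*+o(1)$ at which $\al^b_1=\al^a_2$. For $t_0\le\beta\le\beta_*$ we retain
\begin{equation}\label{keep}
X^0\ \text{on }\al\le\al_1^a,\qquad X^1\ \text{on }\al_1^b\le\al\le\al_2^a,\qquad X^2\ \text{on }\al\ge\al^b_2.
\end{equation}

\begin{proposition}\label{prop:two}
For small $\dl$, \eqref{keep} defines an entropy solution with two outgoing shocks. They are born at times $t_j+o(1)$ and meet at a point $P=(t_m,r_m)\to(t_*,t_*)$. Their strengths at $P$ are $\dl e_1$ and $\dl e_2$, where $e_1,e_2$ have positive limits.

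To the right of the outgoing characteristic that leaves $P$ on the side ahead of the first shock, the solution is classical up to $t=3t_*$. There $|U|+|y|\ls\dl$ and $|p|\ls1$. On the characteristic $\al=A$,
\begin{equation}\label{emit}
|U|+|y|\ls\dl,\qquad |L_+y|\ls\dl\Big(1+\sum_{j=1,2}(\beta-\hat\beta_j)_+^{-1/2}\Big),
\end{equation}
where the $j$th term is absent for $\beta<\hat\beta_j$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:dev}(i), the sheets are $C^1$ in $(\al,\beta)$, and $t_\beta=1+o(1)$.

We claim that $q_\al>0$ on the retained set, except at the birth points. Away from those points, this follows from (H2). Near a birth point, in centred labels,
\[
q^a_\al=b_2\al^2-b_1\beta+O(|\al|^3+|\al\beta|+\beta^2).
\]
For $\beta\le0$ the claim is clear. For $\beta=s^2$, \eqref{xi} shows that the retained labels satisfy $b_2\al^2\ge2b_1s^2$. Since $q^b_\al-q^a_\al=o(s^3)$, the claim follows.

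For fixed $\beta$, the three arcs in \eqref{keep} join continuously by \eqref{jumps}, and $q$ increases strictly along them. So $t$ is a continuous function of $(\beta,q)$. Off the shock curves,
\[
\p_qt=\dl\nu,\qquad \p_\beta t=(1-\dl\nu\mu)t_\beta=1+o(1).
\]
Hence $(\beta,q)\mapsto(t,q)$ is injective, and we obtain a single-valued piecewise $C^1$ solution.

On each shock, the states lie on the outgoing Hugoniot curve, and $[w]>0$. Differentiating $[\phi]=0$ gives $\dot r[v]=[B]$, so the speed is the correct one. Lemma \ref{lem:RH} gives the Lax conditions.

By (H4), $X^0$ has $q_\al\ge C^{-1}$ for $\al\le\al_1^a(\beta_*)$ and $\beta\le4t_*$. Together with the state of rest for $\al\le-A$, this gives the classical solution on the right.

Finally, $2cy=\dl^2Z_\beta/t_\beta-\dl\hat S$ and $L_+=t_\beta^{-1}\p_\beta$. For $D$ bounded in $\mathcal D^3$, one has $\p_\beta D=O(s)$ and $\p^2_\beta D=O(s^{-1})$. This proves \eqref{emit}.
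\end{proof}

\subsection{Existence of two-shock profiles}

\begin{proposition}\label{prop:data}
The radial $C_0^\infty$ data with a two-shock profile form a nonempty set, open in $H^{k+1}\times H^k$ for large $k$.
\end{proposition}

\begin{proof}
By conservation of energy, the map from data to profiles is continuous into $H^k(\R)$. Let $\tilde f$ be close to a two-shock profile in this norm. Apply the finite-dimensional implicit function theorem to $E_2=E_3=0$, with $\dl=0$, $D=0$ and the model built from $\tilde f$. By \eqref{det}, this gives (H1). Property (H2) follows as in the proof of Proposition \ref{prop:two}, and (H3) follows from \eqref{expand}. Condition (H4) is a strict inequality, uniform at infinity. Hence the set is open.

For an example, take an even $h\in C_0^\infty([-1,1])$ with $\int h=1$, $h''(0)<0$ and $h'<0$ on $(0,1)$. Choose $f\in C_0^\infty(\R)$ with $\int f=0$ such that
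\[
f'(\al)=2h(\al)+h(\al-6)\quad(\al\le9),\qquad f'<1/8\quad(\al\ge9).
\]
Take the intervals $(-x_1,x_1)$ and $(6-x_2,6+x_2)$. By symmetry, \eqref{area} reduces to
\[
x_1=2\tau\int_0^{x_1}h,\qquad x_2=\tau\int_0^{x_2}h.
\]
Thus (H1) holds with $\tau_1=1/(2h(0))$ and $\tau_2=1/h(0)<2$. Property (H2) holds because $h(x)<x^{-1}\int_0^xh$ for $x>0$. For $\tau\ge2$ we have $x_1=\tau$ and $x_2=\tau/2$. So (H3) and (H4) hold with $\tau_*=4$.

Let $F\in C_0^\infty(\R)$ satisfy $F'=-f$, and put $\psi=r^{-1/2}F(t-r+L)$ with $L$ large. Then $\Box\psi=-\frac14r^{-5/2}F$, so $\|\p_t^i\Box\psi\|_{L^2}\ls(L+t)^{-2}$ for every $i$. By the energy inequality, the Cauchy data of $\psi$ have a profile within $O(1/L)$ of $f(\cdot+L)$ in $H^k$. Definition \ref{def} is translation invariant, so openness completes the proof.
\end{proof}

\section{The flow behind the shocks}\label{s4}

\subsection{Estimates away from the axis}

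The next lemma will be used twice. It compares $p$ with the solution of
\begin{equation}\label{ode}
\dot p=-(1+\theta)p^2-\frac p{2r},\qquad \dot r=1.
\end{equation}
If $|p|\le3p_*$ initially, the solution of \eqref{ode} at most doubles in size in time $3t_*$.

\begin{lemma}\label{lem:prop}
Fix $M\ge1$ and $r_0>0$. Let $U$ be a small $C^1$ solution in a region
\[
G\subset\{t_0\le t\le3t_*,\ r_0\le r\le t+o(1)\},
\]
which may depend on $\dl$, with $|p|+|y|\le2M$. Suppose that each backward characteristic stays in $G$ until it reaches an entry point on $\p G$, and that the following hold.
\begin{itemize}
\item[(a)] At entry points of incoming characteristics, $z,y=o(1)$.
\item[(b)] At entry points of outgoing characteristics, $w=o(1)$. For each fixed $d>0$, $p=o(1)$ at those with $t-r\ge d$. Moreover, $p$ is within $o(1)$ of a value for which the solution of \eqref{ode} is bounded by $M$ up to $t=3t_*$.
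\end{itemize}
Then $U,y=o(1)$ in $G$, and $p$ stays within $o(1)$ of that solution of \eqref{ode}. In particular, $|p|\le M+o(1)$, and $p=o(1)$ where $t-r\ge d$. Also $\int|p|\,dt=o(1)$ along incoming characteristics.
\end{lemma}

\begin{proof}
Gronwall's inequality in \eqref{RI} gives $U=o(1)$. Hence $t-r$ changes by $o(1)$ along outgoing characteristics. By \eqref{Ric}, with constants depending on $M$ and $r_0$,
\[
L_+p=-(1+\theta)p^2-\frac p{2r}+O(|U|+|y|),\qquad L_-y=O(|U|+|p|+|y|).
\]
Let $Y(t)$ be the supremum of $|y|$ up to time $t$. Where $t-r\ge2d$, the first equation gives $|p|\le o(1)+C\int_{t_0}^tY$. An incoming characteristic spends time $O(d)$ in $\{t-r\le2d\}$. The second equation therefore gives
\[
Y(t)\le o(1)+Cd+C\int_{t_0}^tY,
\]
with $C$ independent of $d$. Since $d$ is arbitrary, $Y=o(1)$. The equation for $p$ is now an $o(1)$ perturbation of \eqref{ode}, and the other assertions follow.
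\end{proof}

\subsection{Passage through the axis}

Let $\underline C$ be the incoming characteristic that leaves $P$ behind the second shock. It begins as the curve $\beta=\beta_*$ on $X^2$.

\begin{proposition}\label{prop:in}
For small $\dl$, the solution extends without shocks to the whole region $t\ge t_0$ lying to the left of both $\al=A$ and $\underline C$, including the axis. It is $C^1$ for $r>0$, and $\p^2\phi\in L^4_tL^\infty$. In this region:
\begin{itemize}
\item[(i)] $U=o(1)$. Where $r\ge r_0$, for any fixed $r_0>0$, one has $y=o(1)$ and $|p|\le2p_*+o(1)$.
\item[(ii)] For each fixed $d>0$, one has $|\p^2\phi|\le o(1)\,r^{-1/10}$ where $t-r\ge d$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1. The part near the cone.} Let $G$ be the part of the region to the right of the outgoing characteristic from $(t_0,t_0/2)$. Outgoing characteristics enter $G$ on $t=t_0$. Incoming ones enter on $t=t_0$ or on $\al=A$. Lemma \ref{lem:cl}, \eqref{A} and \eqref{emit} verify the hypotheses of Lemma \ref{lem:prop}.

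The conclusion of that lemma improves its a priori bound. So (B), patched with $X^2$ near $\al=A$, gives a $C^1$ solution in all of $G$. It satisfies (i), and $p=o(1)$ where $t-r\ge d$. The left boundary of $G$ is $t-r=t_0/2+o(1)$.

\emph{Step 2. Second derivatives in $G$.} The solution is $C^2$ away from the two incoming characteristics that leave the birth points. Put $y_1=L_+y$ and $p_1=L_-p$. The commutator is
\[
[L_-,L_+]=\frac{L_-\lambda_+-L_+\lambda_-}{2c}\,(L_+-L_-),
\]
and its coefficient is $O(|U|+|p|+|y|)$. Apply $L_+$ to the equation for $y$ in \eqref{Ric} and $L_-$ to the equation for $p$. Using \eqref{Ric} again for $L_+p$ and $L_-y$, we get
\[
L_-y_1=O(|y_1|+|U|+|p|+|y|),\qquad L_+p_1=O(|p_1|+|U|+|p|+|y|).
\]
The quantity $p_1$ is a derivative tangent to the two exceptional characteristics, and is continuous across them.

By Lemmas \ref{lem:cl} and \ref{lem:prop}, $p_1=o(1)$ where $t-r\ge d$. By \eqref{emit} and the last assertion of Lemma \ref{lem:prop},
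\[
|y_1|\le o(1)\Big(1+\sum_j|r-r_j(t)|^{-1/2}\Big),
\]
where $r=r_j(t)$ are the exceptional characteristics. Here we used that the incoming flow in $G$ is uniformly bi-Lipschitz, since $\p_r\lambda_-$ is bounded.

Now $2c\,\p_rp=L_+p-p_1$ and $2c\,\p_ry=y_1-L_-y$. So on the time slices of $G\cap\{t-r\ge d\}$, $U$ is $o(1)$ in $W^{2,5/3}$. In one variable this space embeds in $H^{19/10}$.

\emph{Step 3. The rest of the region.} Put $\kappa=t_0/16$. Let $B_t$ be the part of the time slice of our region on which $t-r\ge2\kappa$; it is a disc. Suppose that $\p\phi$ is $o(1)$ in $H^{19/10}(B_{t'})$. By Lemma \ref{lem:cl}(iii), this holds for $t'=t_0$.

Subtract a constant from $\phi$, extend the data radially to $\R^2$, and apply (C) for time $\kappa$. Keep the solution in the domain of determinacy of $B_{t'}$. At time $t'+\kappa$, this domain contains the part of our region where $t-r\ge5\kappa$. The set $G$ contains the part where $t-r\le7\kappa$, up to $\al=A$. The two solutions agree on the overlap by uniqueness of $C^1$ solutions. With Step 2, this gives the same smallness on $B_{t'+\kappa}$.

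After a bounded number of steps, $\underline C$ has entered $\{t-r\ge3\kappa\}$. One more application of (C) then covers the rest of the region.

The components of $\p^2\phi$ are radial functions times angular harmonics of order at most two, and they are $o(1)$ in $H^{9/10}$. The trace theorem on circles and scaling give continuity for $r>0$ and the bound $o(1)r^{-1/10}$. This proves (ii) and the rest of (i).
\end{proof}

\section{The converging shock and proof of Theorem \ref{thm}}\label{s5}

\subsection{The merger}

Let $U_0,U_1,U_2$ be the three states at $P$, from right to left. They are $O(\dl)$. By Lemma \ref{lem:RH},
\[
w_2-w_0=\dl(e_1+e_2),\qquad z_2-z_0=K_0\dl^3(e_1^3+e_2^3)+O(\dl^4).
\]
We look for a middle state $U_m$ that is joined to $U_0$ by an outgoing jump and to $U_2$ by an incoming jump:
\[
z_m-z_0=K(w_m-w_0)^3,\qquad w_m-w_2=K(z_m-z_2)^3.
\]
The implicit function theorem gives a unique small solution. Its strengths are $J=w_m-w_0=\dl(e_1+e_2)+O(\dl^9)$ and
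\begin{equation}\label{echo}
j=z_m-z_2=3K_0\,e_1e_2(e_1+e_2)\,\dl^3+O(\dl^4).
\end{equation}
Both are positive, by \eqref{K0}. So both jumps are Lax shocks.

By (B), there is a local solution with an outgoing shock and a converging shock $r=R(t)$ leaving $P$. By the Lax inequalities, the states ahead of them are those already constructed in Propositions \ref{prop:two} and \ref{prop:in}. It remains to estimate the solution in the wedge between the shocks. In the wedge, outgoing characteristics enter on the converging shock, and incoming ones enter on the outgoing shock.

Put $r_1=\min(1,t_*/4)$. Let $G_1$ be the part of the wedge, with $t\le3t_*$, covered by outgoing characteristics that enter at a point with $R\ge r_1/3$.

\begin{lemma}\label{lem:G1}
In $G_1$ one has $U,y=o(1)$, $p=O(1)$, $J\approx\dl$ and $j\approx\dl^3$, for as long as the solution exists.
\end{lemma}

\begin{proof}
The set $G_1$ is closed under backward characteristics and lies in $r\ge r_1/3$. Assume that $U$ is small and $|p|+|y|\le2M$ there, with $M$ fixed below.

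By \eqref{j}, \eqref{J} and \eqref{echo}, $j\approx\dl^3$ and $J\approx\dl$. On the outgoing shock we then have $z_b,y_b=O(\dl)$. On the converging shock, $w_b=o(1)$ and $p_b=p_a+o(1)$, by \eqref{pb}. These relations also determine the derivatives at the vertex $P$, where the assumed bound therefore holds.

We check hypothesis (b) of Lemma \ref{lem:prop}. The converging shock crosses the labels $\al_2^b(\beta_*)\le\al\le A$ in time $O(\dl)$. There \eqref{model} gives
\[
p_a=-\frac{f'(\al)}{\sqrt t\,\big(1-\tau(t)f'(\al)\big)}+o(1).
\]
The displayed fraction, with its sign, solves \eqref{ode} with $r=t$. By (H4), it stays bounded up to $t=3t_*$. After the shock has crossed $\al=A$, Proposition \ref{prop:in} gives $|p_a|\le3p_*$, and $p_a=o(1)$ where $t-r\ge d$.

So (b) holds for some $M$ independent of $\dl$. Lemma \ref{lem:prop} improves the assumed bound, and a continuity argument finishes the proof.
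\end{proof}

\subsection{Focusing}

By Lemma \ref{lem:G1} and (B), the converging shock reaches $R=r_1$. Let $m$ be the value of $j\sqrt R$ at that time, so that $m\approx\dl^3$. Put
\[
G_2=\{R(t)\le r\le r_1\},\qquad \Lambda(r)=\eta\,r^{-3/4}+m\,r^{-3/2}.
\]
By Proposition \ref{prop:in} and Lemma \ref{lem:G1}, we can choose $\eta=o(1)$ so that, on the shock in $G_2$,
\begin{equation}\label{ahead}
|U_a|\le\eta,\qquad |p_a|+|y_a|+|v_a|/R\le\eta R^{-1/10},
\end{equation}
and so that $|\p_tz|\le\eta$ on $G_1\cap\{r=r_1\}$.

\begin{lemma}\label{lem:G2}
There are constants $M_1$ and $c_1>0$, depending only on $\gamma$, such that the following holds for small $\dl$. As long as $R(t)\ge m^2/c_1^2$, one has in $G_2$
\begin{equation}\label{boot}
|\p_tw|+|\p_tz|\le M_1\Lambda(r),\qquad \tfrac12m\le j\sqrt R\le2m.
\end{equation}
Moreover, $|p|+|y|\ls\Lambda(r)$, and the part of the wedge with $r\ge r_1$ lies in $G_1$.
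\end{lemma}

\begin{proof}
Assume \eqref{boot}; we shall improve it. In this proof, implicit constants depend only on $\gamma$. We take $M_1$ large and then $c_1$ small. For $m^2/c_1^2\le r\le r_1$ and small $\dl$,
\begin{equation}\label{Lam}
r\Lambda(r)\le2c_1,\qquad \int_r^{r_1}\Lambda\le3c_1.
\end{equation}

\emph{Step 1. Consequences of the assumption.} We have $j\le2c_1$, so $\dot R=-1+O(c_1)$. The outgoing characteristic that enters at $R=r_1/3$ therefore stays in $r<r_1$ during the time considered. This proves the last assertion of the lemma.

At a point $(t,r)\in G_2$, the shock passed the radius $r$ at most a time $2r$ earlier. Integrating in $t$ and using \eqref{ahead}, we get
\[
|U|\ls M_1c_1,\qquad |v|\ls M_1r\Lambda.
\]
By \eqref{RI}, it follows that $|p|+|y|\ls M_1\Lambda$.

The characteristic speeds are $\pm1+O(M_1c_1)$. Suppose that the outgoing characteristic through $(t,r)$ enters at $(t',r')$. Then $r-r'$ and $r'-R(t)$ both equal $(1+O(M_1c_1))(t-t')$. Hence
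\begin{equation}\label{half}
r'\ge0.49\,r.
\end{equation}
The backward incoming characteristic through $(t,r)$ stays in $G_2$ until it reaches $r=r_1$.

\emph{Step 2. The strength.} By \eqref{j}, \eqref{ahead} and \eqref{Lam}, $\log(j\sqrt R)$ varies by $O(M_1c_1)$. This improves the second part of \eqref{boot}.

\emph{Step 3. The gradient.} Differentiate \eqref{RI} in $t$, and use $r$ as the parameter along the characteristics. Put $\omega=\sqrt r\,\Lambda=\eta r^{-1/4}+mr^{-1}$. Step 1 and \eqref{Lam} give
\[
\begin{aligned}
\frac d{dr}(\sqrt r\,\p_tw)&=\frac{\sqrt r\,\p_tz}{2r}+O\Big(\frac{M_1^2c_1\omega}r\Big)&&\text{on outgoing characteristics},\\
\frac d{dr}(\sqrt r\,\p_tz)&=\frac{\sqrt r\,\p_tw}{2r}+O\Big(\frac{M_1^2c_1\omega}r\Big)&&\text{on incoming characteristics}.
\end{aligned}
\]
On the shock, \eqref{pb} and \eqref{ahead} give
\[
|\p_tw|=|S-\lambda_+p_b|\ls(1+M_1c_1^3)\Lambda.
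\]
On $r=r_1$ we have $|\p_tz|\le\Lambda$.

Let $\mathsf w(r)$ and $\mathsf z(r)$ be the suprema of $\sqrt r|\p_tw|$ and $\sqrt r|\p_tz|$ at radius $r$, extended by zero outside $G_2$. Impose $M_1^2c_1\le1$. Then \eqref{half} gives
\[
\mathsf w(r)\le C\omega(r)+\int_{0.49r}^r\frac{\mathsf z(r')}{2r'}\,dr',\qquad
\mathsf z(r)\le C\omega(r)+\int_r^\infty\frac{\mathsf w(r')}{2r'}\,dr',
\]
where $C$ does not depend on $M_1$.

The two integral operators are positive. They multiply $r^{-n}$ by $(0.49^{-n}-1)/(2n)$ and by $1/(2n)$, respectively. The product of these factors is less than $0.79$ for $n=1/4$, and less than $0.27$ for $n=1$. Iterating the two inequalities therefore gives $\mathsf w+\mathsf z\le C'\omega$, with $C'$ independent of $M_1$. Taking $M_1=2C'$ improves the first part of \eqref{boot}.

The same estimates hold at the initial vertex of $G_2$. The lemma follows by continuity.
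\end{proof}

\subsection{Proof of Theorem \ref{thm} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm}]
The first assertion is Proposition \ref{prop:data}. Lemma \ref{lem:cl} and Propositions \ref{prop:two} and \ref{prop:in} give the solution on the whole plane up to time $t_m$, and give (i).

Lemmas \ref{lem:G1} and \ref{lem:G2} bound the $C^1$ norm in the wedge and keep both shock strengths positive. By (B), the solution continues until the time $T$ at which $R(T)=m^2/c_1^2\approx\dl^6$. The states ahead of the two shocks cover the rest of the plane.

We have $\dot R=-1+O(\eta+mR^{-1/2})$ for $R\le r_1$, and $\dot R=-1+o(1)$ before. Since $m\to0$, it follows that $T=2t_*+o(1)$.

Throughout, $[\rho]\approx j\approx\dl^3R^{-1/2}$. At time $T$ we have $j\ge c_1/2$, while the state ahead is $o(1)$. Since $[\rho]\approx-[v]\approx j$ with constants depending only on $\gamma$, we obtain \eqref{big} with $c_0=c_0(\gamma)$.

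Finally, lengths and times in the original variables are larger by the factor $\dl^{-1}=\ve^{-2}$. This gives $T^*_\ve=T/\dl$, the bounds in (ii), and $R(T^*_\ve)\approx\ve^{10}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\tilde U$ be such a solution and let $U$ be the one constructed above. Both are continuous in time with values in $L^1_{loc}$. Let $t'$ be the last time up to which they agree, and suppose that $t'$ is less than the final time. At time $t'$, $U$ is singular on at most two circles $r=r_i>0$, which carry shocks or birth points.

The energy $\frac12\rho v^2+\rho^\gamma/(\gamma(\gamma-1))$ is a strictly convex entropy near the state of rest, and weak Lax shocks dissipate it. So $\tilde U$ satisfies the energy inequality in $r>0$. Since $\tilde U$ is bounded, the inequality extends across the axis. Away from its singular circles, $U$ has gradient in $L^1_tL^\infty$. The relative entropy method \cite[Chapter V]{Da} therefore gives $\tilde U=U$ for a short time outside the cones $|r-r_i|\le2(t-t')$.

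Near $r_i$, introduce the extra unknown $\ell=r/r_i$. Then \eqref{cons} becomes the homogeneous system
\[
\p_t(\ell\rho)+\p_r(\ell\rho v)=0,\qquad \p_tv+\p_rB=0,\qquad \p_t\ell=0.
\]
Its speeds $\lambda_-<0<\lambda_+$ are distinct. Modify the common data outside a short interval around $r_i$, so that they are Lipschitz there, equal $(\rho,v,\ell)=(1,0,1)$ far away, and have total variation $O(c_*)$. For a short time, the Lipschitz solution of the modified problem away from $r_i$ can be glued to $U$, and also to $\tilde U$. This gives two admissible solutions on the line with the same data and small total variation. For small $c_*$ they coincide, by (D).

Hence $\tilde U=U$ beyond $t'$, a contradiction. If also $c_*<c_0$, then \eqref{big} shows that $\tilde U$ cannot exist up to $T^*_\ve$.
\end{proof}

\end{document}
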